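# The anisotropic KPZ equation at fixed coupling: sharp superdiffusivity and the Edwards–Wilkinson limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the regularised two-dimensional anisotropic KPZ equation with an arbitrary fixed coupling constant $\lambda>0$. Under a logarithmically corrected diffusive scaling, we prove that it converges as a process to the Edwards–Wilkinson equation with diffusivity $\lambda\sqrt{2/\pi}$. Its bulk diffusivity is asymptotic to $\lambda\sqrt{\log t/\pi}$, and the height increment at a point is asymptotically normal with variance $(\log t)/2\pi$. The same proof gives the scaling limit and the $\sqrt{\log t}$ viscosity law for the two-dimensional Navier–Stokes equation with thermal noise.

## 1. Introduction

On the torus $\mathbb T_N=(\mathbb R/2\pi N\mathbb Z)^2$ consider the anisotropic KPZ (AKPZ) equation

$$\partial_tH=\tfrac12\Delta H+\lambda\,\Pi\big[(\partial_1H)^2-(\partial_2H)^2\big]+\Pi\xi,\qquad H=\Pi H. \tag{1.1}$$

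Here $\xi$ is space-time white noise, and $\Pi$ projects onto the Fourier modes in the unit disc (or in $[-1,1]^2$; the choice plays no role). This is the regularisation of [CES, CET1]. We omit the modes beyond the cutoff, which are independent Ornstein–Uhlenbeck processes. The projected Gaussian free field, modulo constants, is invariant. The Green–Kubo bulk diffusivity of the stationary solution is

$$D_N(t)=1+\frac{\lambda^2}{t\,|\mathbb T_N|}\,\mathbf E\Big(\int_0^t\!\!\int_{\mathbb T_N}\big[(\partial_1H)^2-(\partial_2H)^2\big]\,dx\,ds\Big)^2. \tag{1.2}$$

Wolf's renormalisation group computation [W] predicts that (1.1) has a Gaussian fixed point.

### 1.1 Previous results

- Cannizzaro, Erhard and Schönbauer [CES] proved tightness and non-triviality in the *weak coupling* regime $\lambda=\hat\lambda/\sqrt{\log N}$. Cannizzaro, Erhard and Toninelli [CET2] identified that limit as the Edwards–Wilkinson equation with diffusivity $(1+2\hat\lambda^2/\pi)^{1/2}$.
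- For *fixed* $\lambda$, the same three authors [CET1] proved that the diffusivity grows like $\sqrt{\log t}$ up to factors $(\log\log t)^{\pm(5+\delta)}$, in the sense of Laplace transforms. They also bounded the height variance by $C\log t$, and predicted a Gaussian limit after a logarithmic correction of the scaling.
- At fixed coupling, Gaussian limits are known in the different $(\log t)^{2/3}$ universality class: for stochastic Burgers equations [CMT, CKM] and for asymmetric exclusion [M]. In the $\sqrt{\log t}$ class, sharp results are known for a single particle in a frozen random drift [CMOW, ABK].
- For two-dimensional fluids, the $\sqrt{\log t}$ law was predicted in [WAG, FNS]. A $\log\log t$ lower bound is known for a lattice gas [LRY]. The weak coupling regime of the Navier–Stokes equation is treated in [CK, KRYZ].

To my knowledge, neither the exact order of the diffusivity nor a scaling limit was known at fixed coupling for AKPZ or Navier–Stokes.

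### 1.2 Results

Throughout, $\lambda>0$ is fixed and arbitrary. Set

$$H^\varepsilon(t,x)=H\Big(\frac{t}{\varepsilon^2\sqrt{\log(1/\varepsilon)}},\frac x\varepsilon\Big),$$

regarded as a periodic function on $\mathbb R^2$.

**Theorem 1 (scaling limit).** *Let $\varepsilon\to0$ and $N\to\infty$, with either $\varepsilon N=1$ (put $\mathbb D=\mathbb T_1$) or $\varepsilon N\to\infty$ (put $\mathbb D=\mathbb R^2$). Assume that the law of $H(0)$ modulo constants has bounded relative entropy with respect to the invariant measure, and that $H^\varepsilon(0)$ converges in law in $\mathcal S'(\mathbb R^2)$ to $\mathfrak h_0$. Then, for every $T$, $H^\varepsilon$ converges in law in $C([0,T];\mathcal S'(\mathbb R^2))$ to the solution on $\mathbb D$ of*

$$\partial_t\mathfrak h=\frac{\nu_*}2\Delta\mathfrak h+\sqrt{\nu_*}\,\xi,\qquad \mathfrak h(0)=\mathfrak h_0,\qquad \nu_*=\lambda\sqrt{2/\pi}. \tag{1.3}$$

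The hypotheses hold for the stationary solution if the additive constant is fixed by $\int H^\varepsilon(0)\varphi_0=0$, for a test function $\varphi_0$ of integral one.

**Theorem 2 (diffusivity).** *As $t\to\infty$, uniformly in $N\ge\sqrt t$,*
$$D_N(t)=(1+o(1))\,\lambda\sqrt{\frac{\log t}{\pi}}.$$

**Theorem 3 (height).** *For the stationary solution, as $t\to\infty$ with $N\ge\sqrt t$, the variable $(H(t,0)-H(0,0))/\sqrt{\log t}$ converges to $\mathcal N(0,1/2\pi)$ in law and in second moment.*

Now let $\mathsf P$ be the Leray projection, and consider mean-zero, divergence-free solutions of

$$\partial_tV=\tfrac12\Delta V-\lambda\,\Pi\mathsf P(V\cdot\nabla V)+(-\Delta)^{1/2}\Pi\mathsf P\vec\xi,\qquad V=\Pi V. \tag{1.4}$$

Write $V=\nabla^\perp H$. The stream function $H$ has the same invariant measure as in (1.1).

**Theorem 4 (Navier–Stokes).** *Under the hypotheses of Theorem 1, the rescaled velocity $\nabla^\perp H^\varepsilon$ converges to $\nabla^\perp\mathfrak h$, where $\mathfrak h$ solves (1.3) with $\nu_*=\lambda/\sqrt{2\pi}$. The Green–Kubo viscosity, defined by (1.2) with integrand $V_1V_2$, is asymptotic to $\frac\lambda2\sqrt{\log t/\pi}$, uniformly in $N\ge\sqrt t$.*

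The proofs use the Gaussian invariant measure. They do not cover flat initial data, or other indefinite quadratic forms in (1.1).

### 1.3 Method

In the $(\log t)^{2/3}$ class, the microscopic diffusion transverse to the drift survives in the limit. Here all of it disappears, and the dynamics near the cutoff is not a small perturbation of a linear one. We therefore use exact finite-dimensional correctors and never compute them near the cutoff.

1. For each mode $k$ we define a corrector and a damping rate $\gamma(k)$. An Agmon-type estimate shows that the truncation error is negligible (§3). The main new point is a weight that commutes exactly with the logarithmically divergent part of the generator.
2. We prove a rough lower bound on $\gamma$ (§4).
3. We build two-mode correctors from one-mode correctors (§5). This shows that $\gamma$ asymptotically satisfies a closed mode-coupling equation, which we solve (§6).
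4. Martingale approximations give the theorems (§§7–8).

Several ingredients come from earlier work. The Fock-space form of the generator and the use of weights in the chaos degree follow [GP, CES]. Splitting the generator according to the size of the momenta is used in [GP, CMT]. The recursion in §4 is a diagonal version of those in [LQSY, Y, CET1]. Mode coupling appears as a heuristic in [CET1]. Induction over scales is in the spirit of [CMOW, ABK].

## 2. Setting

### 2.1 A class of equations

Pass to $h(t,x)=H(N^2t,Nx)=\frac1{2\pi}\sum_k h_k(t)e^{ik\cdot x}$. Let $\Lambda$ be the set of nonzero $k\in\mathbb Z^2$ with $k/N$ inside the cutoff, and put $u_k=|k|h_k$. Both models have the form

$$dh_k=\big(-\tfrac12|k|^2h_k+J_k(u)\big)dt+dB_k,\qquad J_k=\sum_{p+q=k}G(p,q)u_pu_q,\qquad k\in\Lambda\cup\{0\}. \tag{2.1}$$

Here $B_{-k}=\overline{B_k}$ and $d\langle B_k,\overline{B_l}\rangle=\delta_{kl}\,dt$. The kernel $G$ vanishes unless $p,q\in\Lambda$ and $p+q\in\Lambda\cup\{0\}$. On that set,

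$$G_{\rm AKPZ}=\frac\lambda{2\pi}\frac{p_2q_2-p_1q_1}{|p||q|},\qquad G_{\rm NS}=\frac\lambda{4\pi}\frac{(p^\perp\!\cdot e)(q\cdot e)+(q^\perp\!\cdot e)(p\cdot e)}{|p||q|},$$

where $p^\perp=(-p_2,p_1)$ and $e=(p+q)/|p+q|$. For $p+q=0$ we take $e=(1,0)$. Thus, for Navier–Stokes, $h_0$ is an auxiliary variable and $J_0=-\frac\lambda{2\pi}\int v_1v_2$ with $v=\nabla^\perp h$. In both cases

$$D_N(t)=1+\frac1s\,\mathbf E\Big(\int_0^sJ_0(u(r))\,dr\Big)^2,\qquad s=t/N^2. \tag{2.2}$$

Put $K(p,q)=|p+q|\,G(p,q)$ and $w_k(p)=G(p,k-p)^2/|p|^2$. We use only the following properties, with constants $C_0,\sigma,\beta>0$ independent of $N$.

**(A1)** $G$ is real, $|G|\le C_0$, $G(p,q)=G(q,p)=G(-p,-q)$, and $\sum_pG(p,-p)=0$.

**(A2)** $K(p,q)+K(q,r)+K(r,p)=0$ whenever $p,q,r\in\Lambda$ and $p+q+r=0$.

**(A3)** For $k,k'\in\Lambda\cup\{0\}$ and $0<r\le N/4$, with sums over $e^{-1}r<|p|\le r$,
$$\Big|\sum w_k-\sigma\Big|\le C_0\frac{1+|k|}r,\qquad \sum\min(w_k,w_{k'})\ge2\beta\sigma-C_0\frac{1+|k|+|k'|}r .$$

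Property (A1) is immediate. Property (A2) says that the nonlinearity conserves $\sum|u_k|^2$. For Navier–Stokes this is conservation of energy. For AKPZ it is the identity $\int\Delta h\,[(\partial_1h)^2-(\partial_2h)^2]=0$.

For (A3) we may assume $1+|k|+|k'|\le r$. Up to an error $O(|k|/|p|)$, the kernels $G(p,k-p)$ equal $\frac\lambda{2\pi}\cos2\theta_p$ and $\frac\lambda{4\pi}\sin2(\theta_p-\theta_k)$ respectively, where $\theta$ is the polar angle and $\theta_0=0$. Comparing the sums with integrals gives (A3) with

$$\sigma=\frac{\lambda^2}{4\pi},\quad 2\beta=1\quad\text{(AKPZ)},\qquad\qquad \sigma=\frac{\lambda^2}{16\pi},\quad 2\beta=1-\frac2\pi\quad\text{(NS)}.$$

We prove Theorems 1–3 for every system (2.1) satisfying (A1)–(A3), with $\nu_*=\sqrt{8\sigma}$ and $D_N(t)\sim\nu_*\sqrt{\frac12\log t}$. This contains Theorem 4.

Constants $c,C$ never depend on $N$, and all $o(1)$ terms are uniform in $N$ and in the momenta involved. Define

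$$\ell(k)=\log\frac{4N}{|k|},\qquad \mathbb S_j=\{p\in\Lambda:\ j\le\ell(p)<j+1\}.$$

Then $\ell\ge1$ on $\Lambda$, and $\sum_{\mathbb S_j}|p|^{-2}\le C$. For $j\ge3$, (A3) applies to the shell $\mathbb S_j$ with $r=4Ne^{-j}$. We also use

$$\sum_{p+q=x,\ 0<|p|\wedge|q|\le P}\frac1{|p||q|}\le C\log\Big(1+\frac P{|x|}\Big)\qquad(x\ne0), \tag{2.3}$$

which holds because the larger of $|p|,|q|$ is at least $|x|/2$. In particular, the sum over all $p,q\in\Lambda$ is at most $C\ell(x)$ for $x\in\Lambda$.

### 2.2 The generator

Let $\mu$ be the centred Gaussian law of $(u_k)_{k\in\Lambda}$ with $u_{-k}=\overline{u_k}$ and $\mathbb E[u_k\overline{u_l}]=\delta_{kl}$. Write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the scalar product and norm of $L^2(\mu)$.

We identify the Wick product $:\!u_{k_1}\cdots u_{k_n}\!:$ with the monomial $z_{k_1}\cdots z_{k_n}$. In §§3–6, products are products of polynomials in $z$, and all coefficients are real. The derivative $\partial_k=\partial/\partial z_k=\partial/\partial u_k$ is adjoint to multiplication by $z_k$. Ordinary multiplication by $u_k$ is the operator $z_k+\partial_{-k}$.

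The generator of $u$ is

$$L=-S+A,\qquad S=\tfrac12\sum_k|k|^2z_k\partial_k,\qquad A=A_+-A_+^*,\qquad A_+=\sum_{p,q}K(p,q)z_pz_q\partial_{p+q}.$$

To see this, expand $\sum K(p,q)(z_p+\partial_{-p})(z_q+\partial_{-q})\partial_{p+q}$. By (A1) and (A2), the third-order term vanishes and the second-order terms add up to $-A_+^*$.

As in [CES, §3], the process $u$ is global, $\mu$ is invariant, and the time-reversed process has generator $-S-A$. Put $\|F\|_{\pm1}=\|S^{\pm1/2}F\|$ and $Q_k=|k|J_k$. Then

$$Lz_k=-\tfrac12|k|^2z_k+Q_k,\qquad \langle F,LF\rangle=-\|F\|_1^2. \tag{2.4}$$

We use the Itô trick ([GJ, Lemma 2], [CES, §4]), whose proof needs only the form of the reversed generator. For the stationary process and a centred polynomial $F$,

$$\mathbf E\sup_{s\le t}\Big|\int_0^sF(u(r))\,dr\Big|^2\le Ct\,\|F\|_{-1}^2, \tag{2.5}$$

with $C$ universal. If $F$ has degree two, the fourth moment of the supremum is at most $C(t\|F\|_{-1}^2)^2$.

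### 2.3 Configurations and splittings

A *configuration* $X$ is a finite multiset of elements of $\Lambda$, called particles. The normalised monomials $e_X$ form an orthonormal basis, and we write $F(X)=\langle e_X,F\rangle$.

Let $n(X)$ be the number of particles. Let $X_{\max}$ and $X_{\min}$ be their largest and smallest moduli. Put
$$S(X)=\tfrac12\sum_{x\in X}|x|^2,\qquad \Sigma(X)=\sum_{x\in X}|x|.$$
The operator $L$ preserves the total momentum $\sum_{x\in X}x$.

A *splitting* $X\to Z$ replaces one particle $x$ by two particles $p,q$ with $p+q=x$. For a set $\mathcal C$ of splittings define

$$[g,f]_{\mathcal C}=\sum_{(X\to Z)\in\mathcal C}|\langle e_Z,A_+e_X\rangle|\,|g(Z)|\,|f(X)|,$$

$$\mathrm{out}(X)=\sum_{x\in X}|x|^2\sum_{p+q=x}\frac{\mathbf 1_{\mathcal C}}{|p||q|},\qquad \mathrm{in}(Z)=\sum_{(p,q)}|p||q|\,\mathbf 1_{\mathcal C}.$$

The last sum runs over ordered pairs of distinct particles of $Z$. The indicator requires the corresponding splitting to lie in $\mathcal C$.

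**Lemma 5.** *We have*
$$[g,f]_{\mathcal C}^2\le C_0^2\sum_X\mathrm{out}(X)f(X)^2\,\sum_Z\mathrm{in}(Z)g(Z)^2 .$$
*Moreover $\mathrm{in}\le\Sigma^2\le2nS$. At total momentum $k\neq0$, $\mathrm{out}\le C(\ell(k)+\log n)S$.*

*Proof.* We may assume that $f$ and $g$ have nonnegative coefficients. Summing over the configuration $Y$ of unchanged particles,
$$[g,f]_{\mathcal C}\le C_0\sum_{Y,p,q}\mathbf 1_{\mathcal C}\,|p+q|\,(\partial_{p+q}f)(Y)\,(\partial_p\partial_qg)(Y).$$
Here $(\partial_xf)(Y)^2$ is $f(X)^2$ times the multiplicity of $x$ in $X$. Likewise $(\partial_p\partial_qg)(Y)^2$ is $g(Z)^2$ times the number of ordered pairs in $Z$ with momenta $(p,q)$. Cauchy–Schwarz with weight $|p||q|$ gives the first claim.

The bound on $\mathrm{in}$ is clear. By (2.3), $\mathrm{out}(X)\le C\sum|x|^2\ell(x)$. The probability vector $(|x|^2/2S)_{x\in X}$ has entropy at most $\log n$, and $|k|^2\le2nS$. Hence $\sum|x|^2\ell(x)\le2S(\ell(k)+\log n)$. ∎

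Finally, if $\phi$ is a real function on configurations and $f=e^\phi\psi$, antisymmetry of $A$ gives

$$\langle e^{2\phi}\psi,A\psi\rangle=\sum_{X\to Z}2\sinh\big(\phi(Z)-\phi(X)\big)\langle e_Z,A_+e_X\rangle f(Z)f(X). \tag{2.6}$$

## 3. One-mode correctors

In §§3–4 we fix $k\in\Lambda$ with $\ell=\ell(k)$ large, and set

$$b=(\log\ell)^2,\qquad M=e^b,\qquad m=\ell^{0.3},\qquad n_*=\lceil\ell^{0.55}\rceil .$$

A quantity is *negligible* if it is $O(\ell^{-a})$ for every $a$. For example, $\ell^CM^{-c}$ is negligible.

We consider splittings between configurations with total momentum $k$ and $2\le n\le\ell$. Such a splitting $X\to Z$, with $x\to p,q$, is called

- *weak* if $|x|<X_{\max}/M$ or $|p|\wedge|q|<|x|/M$;
- *long* if it is not weak and $|p|\wedge|q|>MX_{\max}$;
- *short* otherwise.

In a long splitting, $p$ and $q$ are strictly larger than all other particles of $Z$. Hence **each configuration has at most one parent under long splittings**.

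**Lemma 6.**

*(i) The following bounds hold:*
$$[g,f]_{\rm weak}\le C\ell^2M^{-1/2}\|g\|_1\|f\|_1,\qquad [g,f]_{\rm long}\le C\sqrt\ell\,\|g\|_1\|f\|_1,$$
$$[g,f]_{\rm short}\le C\sqrt b\,\|\Sigma g\|\,\|f\|_1 .$$

*(ii) If $X\to Z$ is not weak, then $M^{-1}\le Z_{\min}/X_{\min}\le M$.*

*(iii) There is a function $\rho$, unchanged by long splittings, with $\rho(X)\le X_{\min}\le M\rho(X)$. If $n(X)=2$, then $\rho(X)=X_{\min}$.*

*Proof.* (i) We apply Lemma 5. Since $X_{\max}\ge|k|/\ell$, a particle with $|x|<X_{\max}/M$ satisfies
$$|x|^2\ell(x)\le|x|^2\big(2\ell+\log(X_{\max}/|x|)\big)\le C\ell\, S(X)/M .$$
There are at most $\ell$ such particles. By (2.3), splittings with $|p|\wedge|q|<|x|/M$ contribute at most $CS/M$ to $\mathrm{out}$. So weak splittings have $\mathrm{out}\le C\ell^2S/M$ and $\mathrm{in}\le2\ell S$.

Long splittings have $\mathrm{out}\le C\ell S$, and $\mathrm{in}\le2S$ by uniqueness of the parent. Short splittings satisfy $|p|\wedge|q|\le M^2|x|$, so $\mathrm{out}\le CbS$ by (2.3).

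(ii) The lower bound follows from $|p|\wedge|q|\ge|x|/M$. The upper bound is clear if a smallest particle of $X$ survives. Otherwise $|x|=X_{\min}$. Since $n(X)\ge2$, some other particle survives, and so $Z_{\min}\le X_{\max}\le M|x|$.

(iii) Following parents as far as possible gives a unique chain $X^0\to X^1\to\dots\to X^j=X$ of long splittings. Set $\rho(X)=X^0_{\min}$. The minimum is nondecreasing along the chain, so $\rho(X)\le X_{\min}$.

Suppose $j\ge1$. The particles of $X^0$ that survive the first step are smaller than $X^i_{\max}/M$ for all $i\ge1$, so they are never split. One of them realises $X^1_{\min}$. Thus $X_{\min}\le X^1_{\min}\le M\rho(X)$, by (ii). ∎

Write $Q_k=Q_k^>+Q_k^<$, where $Q_k^>$ is the part supported on $\{X_{\min}\ge e^{2m}|k|\}$. By (2.3),

$$\|Q_k^>\|_{-1}^2\le C\ell|k|^2,\qquad\|Q_k^<\|_{-1}^2\le Cm|k|^2. \tag{3.1}$$

Let $\Omega$ be the set of configurations with total momentum $k$, with $2\le n\le n_*$, and with $X_{\min}\ge e^m|k|$. By (2.4), there is a unique $\psi_k$ supported on $\Omega$ such that $\mathbf 1_\Omega L\psi_k=-Q_k^>$. It satisfies

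$$\|\psi_k\|_1^2=\langle\psi_k,Q_k^>\rangle\le C\ell|k|^2. \tag{3.2}$$

Define $\gamma(k)=\frac12|k|^2+\langle Q_k,\psi_k\rangle$. Let $r_k$ be the restriction of $A\psi_k$ to the configurations outside $\Omega$ with $n\ge2$. Then

$$L(z_k+\psi_k)=-\gamma(k)z_k+Q_k^<+r_k. \tag{3.3}$$

**Proposition 7.** *Both $\|\psi_k\|$ and $\|r_k\|_{-1}/|k|$ are negligible.*

*Proof.* The first claim follows from (3.2), because $S\ge e^{2m}|k|^2$ on $\Omega$. For the second, put

$$\phi(X)=b\,\min\Big\{\frac1{10},\ \frac{n(X)-2}{n_*}+\frac1m\log_+\frac{e^{2m}|k|}{\rho(X)}\Big\},\qquad f=e^\phi\psi_k .$$

The function $\phi$ vanishes on the support of $Q_k^>$. Testing the equation for $\psi_k$ against $e^{2\phi}\psi_k$ therefore gives
$$\|f\|_1^2=\|\psi_k\|_1^2+\langle e^{2\phi}\psi_k,A\psi_k\rangle .$$

By Lemma 6(ii) and (iii), $\phi$ changes by at most $b/n_*$ along a long splitting, and by at most $3b^2/m$ along a short one. It never changes by more than $b/10$. By (2.6) and Lemma 6(i),

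$$|\langle e^{2\phi}\psi_k,A\psi_k\rangle|\le C\Big(\frac{b\sqrt\ell}{n_*}+\frac{b^2\sqrt{bn_*}}m+\ell^2M^{-2/5}\Big)\|f\|_1^2=o(1)\|f\|_1^2 .$$

Hence $\|f\|_1^2\le2\|\psi_k\|_1^2$.

Suppose that $X\in\Omega$ is joined, in either direction, by a non-weak splitting to a configuration outside $\Omega$ with $n\ge2$. By Lemma 6(ii), either $n(X)=n_*$ or $X_{\min}<Me^m|k|$. In both cases $\phi(X)=b/10$, so $|\psi_k(X)|=M^{-1/10}|f(X)|$. Lemma 6(i) now gives
$$\|r_k\|_{-1}\le C\ell M^{-1/10}\|f\|_1+C\ell^2M^{-1/2}\|\psi_k\|_1,$$
and (3.2) concludes the proof. ∎

## 4. A rough lower bound

The term $Q_k^<$ in (3.3) can be treated as an error once we know that the energy of $\psi_k$ is much larger than $m|k|^2$.

**Proposition 8.** *For large $\ell$, $\|\psi_k\|_1^2\ge\ell^{0.32}|k|^2$.*

*Proof.* **Step 1: a forest.** Take as roots the two-particle configurations with total momentum $k$ and $X_{\min}\ge e^{2m}|k|$. Let $\mathcal T$ consist of the roots and their descendants under long splittings. A long splitting multiplies $X_{\max}$ by more than $M$, so $n\le2+\ell/b$ on $\mathcal T$.

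By induction, every $X\in\mathcal T$ has the following properties.

- Its two largest particles have a sum of modulus at most $X_{\max}/M$.
- All its other particles are smaller than $X_{\max}/M$.
- $\Sigma(X)\le3X_{\max}$ and $S(X)=(1+o(1))X_{\max}^2$.

The children $Z$ of $X$ arise by splitting one of the two largest particles $x$ into $p,q$ with $|p|\wedge|q|>MX_{\max}$. The matrix element of $A_+$ is $\alpha(Z)=2K(p,q)$. For a root, put $\alpha(X)=Q_k(X)$.

Starting from the leaves, define

$$d(X)=1+\sum_{Z\text{ child of }X}\frac{\alpha(Z)^2}{S(X)S(Z)d(Z)}=1+(2+o(1))\sum_x\sum_p\frac{w_x(p)}{d(Z)}.$$

In the last expression $x$ takes two values, and each child corresponds to two values of $p$.

**Step 2: bounds on $d$.** With $s=s(X)=\log(4N/X_{\max})\ge1$, we claim that

$$(s/b^2)^{1/3}\le d(X)\le8\sigma b^{2/3}s^{2/3}. \tag{4.1}$$

The variable $p$ ranges within the shells $\mathbb S_j$ with $j\le s-b$, and it covers all those with $3\le j\le s-b-2$. For $3\le j\le s-b$, the shell has $w_x$-mass $\sigma+o(1)$ by (A3). If $p\in\mathbb S_j$, then $|s(Z)-j|\le1$.

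Assume (4.1) for the children. Using $d\ge1$ in the first two shells,
$$d(X)\le C+(4\sigma+o(1))\int_0^sb^{2/3}t^{-1/3}\,dt=C+(6\sigma+o(1))\,b^{2/3}s^{2/3}.$$
This gives the upper bound, since $b$ is large. The lower bound is trivial if $s\le b^2$. If $s>b^2$, then
$$d(X)\ge(4\sigma-o(1))\int_4^{s-b-1}\frac{dt}{8\sigma b^{2/3}t^{2/3}}=\big(\tfrac32-o(1)\big)(s/b^2)^{1/3}.$$
This proves (4.1).

**Step 3: comparison with $\psi_k$.** Define $F$ on $\mathcal T$ by
$$F(X)=\frac{\alpha(X)F(X^-)}{S(X)d(X)},$$
where $X^-$ is the parent of $X$, and $F(X^-)=1$ for a root. Let $A^{\rm long}$ be the part of $A$ coming from long splittings. The recursion for $d$ gives exactly $(S-A^{\rm long})F=Q_k^>$. By (4.1) and (A3),

$$\|F\|_1^2=\langle F,Q_k^>\rangle=\sum_{\rm roots}\frac{\alpha^2}{Sd}\ge c|k|^2\sum_{3\le j\le\ell/2}(bj)^{-2/3}\ge c|k|^2(\ell/b^2)^{1/3}.$$

Write $F=F_e+F_o$ according to the parity of $n$. Then $A^{\rm long}F_e=SF_o$. Since $L\psi_k=-Q_k^>+r_k$ in degrees at least two,

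$$\|F\|_1^2=\langle F_e,Q_k^>\rangle=\langle F_e,r_k\rangle+\langle SF,\psi_k\rangle+\langle(A-A^{\rm long})F_e,\psi_k\rangle .$$

We have $\Sigma\le C\sqrt S$ on $\mathcal T$, and also on every configuration obtained from $\mathcal T$ by one splitting. By Lemma 6(i), the last term is therefore at most $C\sqrt b\,\|F\|_1\|\psi_k\|_1$. Thus $\|F\|_1\le\|r_k\|_{-1}+C\sqrt b\,\|\psi_k\|_1$, which gives $\|\psi_k\|_1^2\ge c\,b^{-5/3}\ell^{1/3}|k|^2$. ∎

Set $\nu(k)=2\gamma(k)/|k|^2$. We have $\gamma(k)=\frac12|k|^2+\|\psi_k\|_1^2+\langle Q_k^<,\psi_k\rangle$. Hence (3.1), (3.2) and Proposition 8 give

$$\nu(k)=(1+o(1))\frac{2\|\psi_k\|_1^2}{|k|^2},\qquad \ell(k)^{0.32}\le\nu(k)\le C\ell(k). \tag{4.2}$$

Fix a large integer $\ell_0$, independent of $N$, such that the results of §§3–4 hold whenever $\ell(k)\ge\ell_0$.

## 5. Two-mode correctors

Let $k\in\Lambda\cup\{0\}$, and always write $q=k-p$. Call a pair $\{p,q\}$ in $\Lambda$ *admissible* if $|p|\wedge|q|\ge|k|$ and $\ell(p),\ell(q)\ge\ell_0$. For such a pair, $\frac12\le|p|/|q|\le2$.

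Let $\mathcal B$ be any set of admissible pairs. Sums over $p$ in this section are restricted to $\{p,q\}\in\mathcal B$. Define

$$J_k^{\mathcal B}=\sum_pG(p,q)z_pz_q,\qquad f(p)=\frac{G(p,q)}{\gamma(p)+\gamma(q)},$$

$$\Phi=\sum_pf(p)\,(z_p+2\psi_p)\,z_q,\qquad I_k(\mathcal B)=4\sum_p\frac{G(p,q)^2}{\gamma(p)+\gamma(q)} .$$

**Proposition 9.** *There is a polynomial $R$, with no terms of degree below two, such that*

$$J_k^{\mathcal B}=-L\Phi-\tfrac12I_k(\mathcal B)\,|k|z_k+R, \tag{5.1}$$

$$\|R\|_{-1}^2\le C\sum_p\frac{\ell(p)^{0.3}\,w_k(p)}{(\nu(p)+\nu(q))^2},\qquad\Big|\,\|\Phi\|_1-\sqrt{I_k(\mathcal B)/2}\,\Big|\le\|R\|_{-1}. \tag{5.2}$$

*For $k=0$ the term containing $z_k$ is absent.*

*Proof.* The operators $S$ and $A_+$ are derivations, and $A_+^*$ has order two. So for any polynomial $W$,
$$L(Wz_q)=(LW)z_q+W\,Lz_q-2\sum_yK(y,q)z_{y+q}\partial_yW .$$
Apply this with $W=z_p$ and $W=\psi_p$, and use $f(p)=f(q)$, (2.4) and (3.3). This gives (5.1) with

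$$R=2\sum_pf(p)\Big\{Q_p^<z_q+r_pz_q-\tfrac12|q|^2\psi_pz_q+\psi_pQ_q-2\sum_yK(y,q)z_{y+q}\partial_y\psi_p\Big\}.$$

Call the five resulting terms $R_1,\dots,R_5$.

The term $R_1$ is the part of $A_+\sum f(p)z_pz_q$ coming from splittings $x\to y,y'$ with $|y|\wedge|y'|<e^{2\ell(x)^{0.3}}|x|$. For these, $\mathrm{out}(X)\le C\sum_{x\in X}|x|^2\ell(x)^{0.3}$ and $\mathrm{in}\le6S$. By Lemma 5,
$$\|R_1\|_{-1}^2\le C\sum_p\ell(p)^{0.3}|p|^2f(p)^2 .$$

For $2\le a\le5$, let $R_{a,j}$ be the part of $R_a$ with $p\in\mathbb S_j$. Put
$$f_j^2=\sum_{p\in\mathbb S_j}|p|^2f(p)^2,\qquad\delta_j=\max_{p\in\mathbb S_j}\Big(\|\psi_p\|+\frac{\|r_p\|_{-1}}{|p|}\Big).$$
By Proposition 7, $\delta_j$ decays faster than any power of $j$.

The polynomial $R_{a,j}$ has degree at most $j$, so it suffices to test it against $g$ of degree at most $j$ with $\|g\|_1=1$. For such $g$,
$$\sum_y|y|^2\|\partial_yg\|^2=2,\qquad\sum_y\|\partial_yg\|_1^2\le j,\qquad\sum_{y,y'}|y||y'|\,\|\partial_y\partial_{y'}g\|^2\le2j .$$
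Also $\sum_y\|\partial_y\psi_p\|^2\le j\|\psi_p\|^2$. Move the factors $z$ onto $g$ and apply Cauchy–Schwarz. With all sums over $p\in\mathbb S_j$,

$$\begin{aligned}
|\langle g,R_{2,j}\rangle|&\le C\sum_p|f(p)|\,\|r_p\|_{-1}\|\partial_qg\|_1\le C\sqrt j\,\delta_jf_j,\\
|\langle g,R_{3,j}\rangle|&\le C\delta_j\sum_p|f(p)|\,|q|^2\|\partial_qg\|\le C\delta_jf_j,\\
|\langle g,R_{4,j}\rangle|&\le C\delta_j\sum_p|f(p)|\,|q|\sum_{y+y'=q}\|\partial_y\partial_{y'}g\|\le Cj\,\delta_jf_j,\\
|\langle g,R_{5,j}\rangle|&\le C\sum_p|f(p)|\sum_y|y+q|\,\|\partial_{y+q}g\|\,\|\partial_y\psi_p\|\le C\sqrt j\,\delta_jf_j .
\end{aligned}$$

The third line uses (2.3). The fourth uses $\sum_{\mathbb S_j}|f(p)|\le Cf_j$. Summing over $j$ gives $\|R_2+\dots+R_5\|_{-1}^2\le C\sum_jf_j^2$. Since $|p|^2f(p)^2\le Cw_k(p)/(\nu(p)+\nu(q))^2$, the first bound in (5.2) follows.

Finally, pair (5.1) with $\Phi$. The terms $\psi_pz_q$ have degree at least three, so
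$$\|\Phi\|_1^2=\tfrac12I_k(\mathcal B)-\langle\Phi,R\rangle .$$
This gives the second bound. ∎

## 6. The mode-coupling equation and its solution

Let $\mathbb S_i^+=\mathbb S_{i-1}\cup\mathbb S_i\cup\mathbb S_{i+1}$. Let $\mathcal I_i$ be the set of integers in $[i^{0.1},\,i-3i^{0.3}]$.

**Proposition 10.** *As $i\to\infty$, uniformly in $k\in\mathbb S_i^+$,*

$$\nu(k)=(1+o(1))\sum_{j\in\mathcal I_i}U_j(k),\qquad U_j(k)=8\sum_{p\in\mathbb S_j}\frac{w_k(p)}{\nu(p)+\nu(k-p)} . \tag{6.1}$$

*Proof.* Write $\ell=\ell(k)$. Apply Proposition 9 to the set $\mathcal B$ of admissible pairs with $|p|\wedge|q|\ge e^{2m}|k|$, and put $I=I_k(\mathcal B)$.

The difference $Q_k^>-|k|J_k^{\mathcal B}$ involves only the first $\ell_0+1$ shells, so its $\|\cdot\|_{-1}$ norm is at most $C|k|$. The polynomial $W=\psi_k-|k|\Phi$ has no terms of degree below two. Pairing $LW$ with $W$, and using (3.3), (5.1) and Proposition 7, we get
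$$\|W\|_1\le|k|\,(C+\|R\|_{-1}).$$
By (4.2) and (5.2), it follows that
$$\big|(1+o(1))\sqrt{\nu(k)}-\sqrt I\,\big|\le C(1+\|R\|_{-1}).$$

Using (4.2) again, and separating the shells with $j\le\ell^{0.1}$,
$$\|R\|_{-1}^2\le C\sum_{p:\{p,q\}\in\mathcal B}\ell(p)^{-0.02}\frac{w_k(p)}{\nu(p)+\nu(q)}\le C\ell^{0.1}+C\ell^{-0.002}I .$$
Since $\nu(k)\ge\ell^{0.32}$, we conclude that $\nu(k)=(1+o(1))I$.

The shell $\mathbb S_j$ contributes at most $Cj^{-0.32}$ to $I$. The shells with $j\notin\mathcal I_i$ therefore contribute $O(i^{0.1})=o(\nu(k))$. In the remaining shells, every $p$ gives a pair in $\mathcal B$, and $|q|/|p|=1+o(1)$. This proves (6.1). ∎

We have no a priori regularity of $\nu$, so we must show that (6.1) forces it to be nearly constant on shells.

**Proposition 11.** *As $\ell(k)\to\infty$, $\nu(k)=(1+o(1))\sqrt{8\sigma\,\ell(k)}$.*

*Proof.* For $i>\ell_0$, let $\Theta_i$ be the supremum of $\nu(k)/\nu(k')$ over all $N$ and all $k,k'\in\mathbb S_i^+$. It is finite by (4.2).

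Take $i$ large, $k,k'\in\mathbb S_i^+$ and $j\in\mathcal I_i$. By (A3), both $w_k$ and $w_{k'}$ have mass $\sigma+o(1)$ on $\mathbb S_j$. Let $\mathsf p,\mathsf p'$ be the corresponding probability measures. By (A3) they overlap by at least $\beta$. So there are probability measures $\mathsf p_0,\mathsf p_1,\mathsf p_1'$ with
$$\mathsf p=\beta\mathsf p_0+(1-\beta)\mathsf p_1,\qquad\mathsf p'=\beta\mathsf p_0+(1-\beta)\mathsf p_1' .$$

Let $\chi(p)=1/(\nu(p)+\nu(k-p))$, and define $\chi'$ in the same way with $k'$. The points $p$, $k-p$ and $k'-p$ lie in $\mathbb S_j^+$. After multiplication by a common constant, $\chi$ and $\chi'$ therefore take values in $[1,\Theta_j]$. Their denominators share the term $\nu(p)$, so $\chi\le\frac12(1+\Theta_j)\chi'$. With $y=\mathsf p_0(\chi')\ge1$, we obtain

$$\frac{\mathsf p(\chi)}{\mathsf p'(\chi')}-1\le\frac{\beta y/2+1-\beta}{\beta y+1-\beta}\,(\Theta_j-1)\le\Big(1-\frac\beta2\Big)(\Theta_j-1).$$

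Inserting this in (6.1) gives
$$\Theta_i\le(1+o(1))\Big[1+\Big(1-\frac\beta2\Big)\big(\max_{j\in\mathcal I_i}\Theta_j-1\big)\Big].$$
By induction the sequence $(\Theta_i)$ is bounded. Since $\min\mathcal I_i\to\infty$, taking the upper limit then gives $\Theta_i\to1$.

Now fix $N$. For those $i>\ell_0$ with $\mathbb S_i^+$ nonempty, put
$$v_i=\min_{\mathbb S_i^+}\nu,\qquad Y_i=\sum_{\ell_0<j<i}\frac{4\sigma}{v_j}.$$
We have shown that $U_j(k)=(1+o(1))4\sigma/v_j$ in (6.1). The terms of $Y_i$ with $j\notin\mathcal I_i$ sum to $O(i^{0.1})$, so $v_i=(1+o(1))Y_i$. Hence
$$Y_{i+1}^2-Y_i^2=\frac{8\sigma Y_i}{v_i}+\frac{16\sigma^2}{v_i^2}=8\sigma+o(1),$$
uniformly in $N$. Summing over $i$ proves the proposition. ∎

## 7. Proofs of Theorems 1, 2 and 4

From now on $\kappa\ge1$ is a momentum scale, and $\ell=\log(N/\kappa)\to\infty$. Put $\|F\|_*=\|(\kappa^2+S)^{-1/2}F\|$.

For $t\le\kappa^{-2}$, the bound (2.5) and its fourth-moment version hold with $\|F\|_*$ in place of $\|F\|_{-1}$. Indeed, write $F=SW+\kappa^2W$. Apply (2.5) to $SW$, and use $t\kappa^2\|W\|\le\sqrt t\,\|F\|_*$ for the other term.

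Since $G$ is bounded, for every $k$ we have

$$\|\mathbf 1_{X_{\min}\le P}\,J_k\|_*^2\le C\log(2+P/\kappa),\qquad\|J_k\|_*^2\le C\ell. \tag{7.1}$$

### 7.1 Decomposition of the nonlinearity

Let $\kappa_1=\kappa e^{\ell^{0.3}}$ and $\kappa_2=\kappa e^{\ell^{0.6}}$. For $|k|\le\ell\kappa$, including $k=0$, let

- $\mathcal B'$ be the set of admissible pairs with $|p|\wedge|q|\ge\kappa_2$;
- $\mathcal B''$ be the set of admissible pairs with $\kappa_1\le|p|\wedge|q|<\kappa_2$.

Let $\Phi_k'$ and $\Phi_k''$ be the corresponding correctors from Proposition 9, and put $\Phi_k=\Phi_k'+\Phi_k''$. Proposition 11 and (A3) give

$$I_k(\mathcal B')=(1+o(1))\sum_{1\le j\le\ell}\frac{4\sigma}{\sqrt{8\sigma j}}=(1+o(1))\,\nu_*\sqrt\ell,\qquad I_k(\mathcal B'')\le C\ell^{0.1}.$$

Both remainders in (5.2) have squared norm at most $C\sum_{j\le\ell}j^{-0.7}\le C\ell^{0.3}$. The pairs outside $\mathcal B'\cup\mathcal B''$ either have $|p|\wedge|q|<\kappa_1$ or lie in the first $\ell_0+1$ shells. Using (7.1), we obtain

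$$J_k=-L\Phi_k-\tfrac12\nu_k|k|u_k+R_k, \tag{7.2}$$

where, uniformly in $|k|\le\ell\kappa$,

$$\nu_k\sim2\|\Phi_k'\|_1^2\sim\nu_*\sqrt\ell,\qquad\|\Phi_k''\|_1^2+\|R_k\|_*^2\le C\ell^{0.3},\qquad\|\Phi_k\|^2\le C\kappa_1^{-2}\sqrt\ell. \tag{7.3}$$

The last bound holds because $\Phi_k$ involves only modes $|p|\ge\kappa_1$. Likewise $\Phi_k'$ involves only modes $|p|\ge\kappa_2$, and its degree is at most $d=\ell^{0.55}+2$. By (A1), replacing $k$ by $-k$ conjugates all these functions.

For a polynomial $F$, let
$$\mathcal M_t^F=F(u(t))-F(u(0))-\int_0^tLF(u(r))\,dr .$$
This is a continuous martingale. At stationarity, $\mathbf E|\mathcal M_t^F|^2=2t\|F\|_1^2$.

### 7.2 Proof of Theorem 2

Take $\kappa=N/\sqrt t$, so that $s=\kappa^{-2}$ in (2.2) and $\ell=\frac12\log t$. By (7.2),
$$\int_0^sJ_0=\mathcal M_s^{\Phi_0'}+\mathcal M_s^{\Phi_0''}+\Phi_0(u(0))-\Phi_0(u(s))+\int_0^sR_0 .$$
By (7.3), the first term has second moment $(1+o(1))s\nu_*\sqrt\ell$, and every other term has second moment $O(s\ell^{0.3})$. Hence $D_N(t)\sim\nu_*\sqrt\ell$. ∎

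### 7.3 Proof of Theorem 1

Take $\kappa=\varepsilon N$, so that $\ell=\log(1/\varepsilon)$, and put $\tau=\kappa^{-2}\ell^{-1/2}$. For a real Schwartz function $\varphi$,
$$H_t^\varepsilon(\varphi)=\sum_kc_kh_k(\tau t),\qquad c_k=\frac1{2\pi}\int e^{ik\cdot x/\kappa}\varphi(x)\,dx .$$
We have $\kappa^{-2}\sum|c_k|^2\to\|\varphi\|_{\mathbb D}^2$. This denotes the squared $L^2$ norm of $\varphi$ if $\mathbb D=\mathbb R^2$, and of its periodisation if $\mathbb D=\mathbb T_1$. The contribution of $|k|>\ell\kappa$ is negligible. Define

$$W_t^\varepsilon(\varphi)=H_t^\varepsilon(\varphi)-H_0^\varepsilon(\varphi)-\frac{\nu_*}2\int_0^tH_r^\varepsilon(\Delta\varphi)\,dr .$$

Put $\Phi'=\sum_{|k|\le\ell\kappa}c_k\Phi_k'$, and define $\Phi''$ and $\Phi$ in the same way. These functions are real-valued, and summands with different $k$ are orthogonal. Let $\mathcal M_t=\mathcal M^{\Phi'}_{\tau t}$. In Steps 1 and 2 the process $u$ is stationary.

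**Step 1: the bracket.** We have $\langle\mathcal M\rangle_t=\int_0^{\tau t}\mathcal E(u(r))\,dr$, where $\mathcal E(u)=\sum_p|p|^2|\partial_p\Phi'(u)|^2$. By (7.3),
$$\tau\,\mathbb E\mathcal E=2\tau\|\Phi'\|_1^2\longrightarrow\nu_*\|\varphi\|_{\mathbb D}^2 .$$

Gaussian hypercontractivity [J] states that $\|F\|_{L^4}\le3^{d/2}\|F\|$ for real polynomials of degree at most $d$. Applied to the real and imaginary parts of $\partial_p\Phi'$, it gives $\|\mathcal E\|\le3^d\,\mathbb E\mathcal E$.

Since $\mathcal E$ involves only modes $|p|\ge\kappa_2$, we have $\|\mathcal E-\mathbb E\mathcal E\|_{-1}\le C\kappa_2^{-1}\|\mathcal E\|$. By (2.5),
$$\operatorname{Var}\langle\mathcal M\rangle_t\le\frac{Ct\,9^d}{\tau\kappa_2^2}=Ct\,9^d\sqrt\ell\,e^{-2\ell^{0.6}}\longrightarrow0 .$$
Thus $\langle\mathcal M\rangle_t\to\nu_*\|\varphi\|_{\mathbb D}^2\,t$ in probability. By the martingale central limit theorem [EK, Theorem 7.1.4], $\mathcal M$ converges to a Brownian motion with this variance.

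**Step 2: $\sup_{t\le T}|W_t^\varepsilon(\varphi)-\mathcal M_t|\to0$ in probability.** Let $\mathcal Z_t=\int_0^{\tau t}\sum_kc_kJ_k(u(r))\,dr$. By (2.1),
$$H_t^\varepsilon(\varphi)-H_0^\varepsilon(\varphi)=\mathcal Z_t+\frac1{2\sqrt\ell}\int_0^tH_r^\varepsilon(\Delta\varphi)\,dr+\sum_kc_kB_k(\tau t).$$
The variable $H_r^\varepsilon(\Delta\varphi)=-\kappa^{-2}\sum c_k|k|u_k(\tau r)$ has bounded variance, and $\tau\sum|c_k|^2\to0$. So the last two terms tend to zero uniformly on $[0,T]$.

In $\mathcal Z$, the modes $|k|>\ell\kappa$ contribute nothing in the limit, by (7.1) and the Itô trick. For the other modes we insert (7.2). The terms $R_k$ vanish in the limit by the Itô trick, and the martingale of $\Phi''$ vanishes by Doob's inequality. The linear terms give $\frac{\nu_*}2\int_0^tH_r^\varepsilon(\Delta\varphi)\,dr+o(1)$. Therefore
$$W_t^\varepsilon(\varphi)-\mathcal M_t=\Phi(u(0))-\Phi(u(\tau t))+o(1),$$
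uniformly on $[0,T]$ in probability.

By (7.3), $\|\Phi\|$ is negligible. So the right side tends to zero uniformly on a grid of mesh $\delta=\ell^{-3}$.

It remains to control the oscillation between grid points. By (7.1) and the fourth-moment bound,
$$\mathbf E\sup_{t\le\delta}|\mathcal Z_t|^4\le C(\tau\delta\kappa^2\ell)^2=C\delta^2\ell .$$
Summing over the $O(1/\delta)$ grid intervals shows that the largest oscillation of $\mathcal Z$ tends to zero. The same holds for $\mathcal M$ by Step 1, and for $\int_0^tH_r^\varepsilon(\Delta\varphi)\,dr$ by Cauchy–Schwarz. This completes Step 2.

**Step 3: general initial laws.** The processes $W^\varepsilon(\varphi)$, $\mathcal M$ and $H^\varepsilon(\Delta\varphi)$ are functions of $u(0)$ and the noise. Let $\mathbf Q$ be the law of these data and $\mathbf P$ their stationary law. For every event $E$, the entropy inequality gives
$$\mathbf Q(E)\le\frac{\operatorname{Ent}(\mathbf Q|\mathbf P)+\log2}{\log(1+1/\mathbf P(E))}.$$
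Hence the convergences in probability of Steps 1 and 2 persist under $\mathbf Q$. So does the tightness of $\int_0^\cdot H_r^\varepsilon(\Delta\varphi)\,dr$.

Under $\mathbf Q$, the process $\mathcal M$ is still a continuous local martingale, and it is linear in $\varphi$. The martingale central limit theorem applies, also after conditioning on time-zero events of probability bounded below. It follows that $W^\varepsilon/\sqrt{\nu_*}$, tested against any finite set of functions, converges to a cylindrical Wiener process on $L^2(\mathbb D)$ that is independent of $\mathfrak h_0$.

In particular, each $H^\varepsilon(\varphi)$ is tight in $C[0,T]$. By Mitoma's criterion [Mi], this implies that $H^\varepsilon$ is tight in $C([0,T];\mathcal S')$. Every limit point solves (1.3) in the weak sense, and that linear equation has a unique solution. ∎

Theorem 4 is the case $G=G_{\rm NS}$ of these two proofs.

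## 8. Proof of Theorem 3

Let $P_t$ be the Markov semigroup of $u$. By translation invariance it preserves total momentum.

**Lemma 12.** *Let $F$ have real coefficients, $n$ particles and total momentum $k\ne0$. If $\ell_1\ge\max(1,\ell(k))$, then*
$$\|P_tF\|^2\le\frac{C_n\,\ell_1}{t|k|^2}\,\|F\|^2 .$$

*Proof.* For $n_1>n$, let $f_t$ solve $\dot f=\mathbf 1_{n(X)\le n_1}Lf$ with $f_0=F$. Put $\omega(X)=(n(X)+n_0)^2$, where $n_0=C_1\ell_1$. Let $y=\omega f$, and let $y^{(a)}$ be its part of degree $a$. By (2.6) and Lemma 5,
$$|\langle\omega^2f,Af\rangle|\le C\sum_{a\ge1}\frac{\sqrt{a(\ell_1+\log a)}}{a+n_0}\,\|y^{(a)}\|_1\|y^{(a+1)}\|_1\le\tfrac12\|y\|_1^2,$$
provided $C_1$ is large. Hence
$$\|y_t\|^2+\int_0^t\|y_r\|_1^2\,dr\le(n+n_0)^4\|F\|^2 .$$

We have $S(X)\ge|k|^2/(2n(X))$, so $\omega^2S\ge n_0^3|k|^2/2$. Also $\|f_t\|$ is nonincreasing. This proves the stated bound for $f_t$.

For fixed $N$, the operator $A_+$ has norm $O(n_1^{3/2})$ on degree $n_1$, while $\|f_r^{(n_1)}\|\le n_1^{-2}\|y_r\|$. By Duhamel's formula, $f_t\to P_tF$ as $n_1\to\infty$. ∎

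Take $\kappa=N/\sqrt t$, $s=\kappa^{-2}\le1$ and $\ell=\frac12\log t$. Then
$$H(t,0)-H(0,0)=\frac1{2\pi}\sum_k\big(h_k(s)-h_k(0)\big).$$
The terms are centred, and they are orthogonal by translation invariance. The modes $|k|\le\ell\kappa$ contribute $o(\ell)$ to the variance:

- The zero mode contributes $O(\sqrt\ell)$, by Theorem 2.
- Each mode with $0<|k|\le\kappa/\ell$ contributes $O(s\ell)$, by (2.1) and (7.1). There are $O(\kappa^2/\ell^2)$ such modes.
- The modes with $\kappa/\ell<|k|\le\ell\kappa$ contribute at most $C\sum|k|^{-2}=O(\log\ell)$.

It remains to study $Y=\frac1{2\pi}\sum_{|k|>\ell\kappa}h_k$. At a fixed time it is Gaussian, with variance $v\sim\ell/2\pi$. For $n\ge1$, let $F_n$ be the $n$-th Wick power of $Y/\sqrt v$.

The fraction of $\|F_n\|^2$ carried by total momentum $k$ is the probability that $k_1+\dots+k_n=k$. Here the $k_i$ are independent, with law proportional to $|p|^{-2}$ on $\{p\in\Lambda:|p|>\ell\kappa\}$. This probability is at most $C/(\ell^3\kappa^2)$. So the momenta $|k|\le\ell\kappa$ carry a fraction $O(1/\ell)$.

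Applying Lemma 12 to the other momenta gives $\|P_sF_n\|^2\le C_n/\ell$. Therefore all joint moments of $(Y(0),Y(s))/\sqrt v$ converge to those of two independent standard normal variables. Since $2v\sim(\log t)/2\pi$, Theorem 3 follows. ∎
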